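\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Exponential mixing under weak diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a passive scalar on the torus, stirred by alternating piecewise linear shear flows and subject to a small diffusivity $\nu$. This class contains the time-periodic flow of Elgindi, Liss and Mattingly, which is known to mix exponentially for $\nu=0$ and to dissipate at rate $1/|\log\nu|$ for $\nu>0$. We prove (i) that the scalar is mixed at an exponential rate independent of $\nu\in[0,1]$, and that its $L^2$ norm decays like $\nu^{-1}\e^{-\beta t}$ with $\beta$ independent of $\nu$. This answers a question of Tao and Zworski. We deduce (ii) that a time-periodic flow of this class has residual diffusivity: its effective diffusivity converges to a finite positive limit as $\nu\to0$.

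The proof transfers to chaotic flows the method of viscosity-adapted vector fields, which was designed for orientation mixing on the sphere. Two families of such fields, one coming from the past and one from the future, show that the scales on which diffusion acts contribute very little to correlations. The decay rates at two nearby diffusivities are then linked by a Volterra inequality with a small kernel, which can be iterated down to $\nu=0$. This part of the argument applies to general flows in any dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Stirring and diffusion}

A scalar carried by an incompressible flow $u$, with diffusivity $\nu\ge0$, solves
\begin{equation}\label{eq:AD}
\partial_tf+u\cdot\nabla f=\nu\Delta f .
\end{equation}
The interplay of the two effects is already visible for the linear strain $u=(x_1,-x_2)$ of the plane, which admits the solutions
\[
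f(t,x)=\exp\Big(i\xi(t)\cdot x-\nu\int_0^t|\xi(s)|^2\dd s\Big),\qquad \xi(t)=(\e^{-t}\xi_1,\e^t\xi_2).
\]
If $\xi_2\ne0$, the wave number grows exponentially and $f$ tends weakly to zero. Diffusion sets in at time $\frac12|\log\nu|$, and it only helps. One expects a chaotic flow on the torus to behave in the same way, so that solutions with zero mean should satisfy
\begin{equation}\label{eq:goal}
\|f(t)\|_{H^{-1}}\le C\e^{-\beta t}\|f(0)\|_{H^1},\qquad
\|f(t)\|_{L^2}\le C\nu^{-K}\e^{-\beta t}\|f(0)\|_{L^2},
\end{equation}
with constants \emph{independent of $\nu$}. This does not follow directly from the case $\nu=0$. Inviscid mixing rests on cancellations between thin filaments, and diffusion damps these filaments by unequal amounts. The comparison arguments of \cite{CKRZ,FI,CDE} turn inviscid mixing into decay of the $L^2$ norm, but at a rate that vanishes with $\nu$.

Estimates that are uniform in $\nu$ are available in three settings. The first is algebraic mixing by shear flows. The vector field method gives such estimates in the monotone case \cite{CZ} and for kinetic equations \cite{CLN}. Coti Zelati, Dietert and G\'erard-Varet \cite{CDG} extended it to transport on the sphere, where the inviscid vector field has to be adapted to the viscosity. Sharp rates for general profiles are in \cite{AB,LL}. The second setting is that of random flows, where \eqref{eq:goal} holds with a random prefactor \cite{BBP,CIS,NS}; see also \cite{ACF}. The third is that of contact Anosov flows, such as geodesic flows in negative curvature \cite{DZ,TZ}.

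Here we prove \eqref{eq:goal} for deterministic Lipschitz flows on the flat torus, which can be taken periodic in time.

\subsection{The model}
Let $\TT=\RR/\ZZ$. Fix $m\ge2$ and $b\ge1$. For $n\in\ZZ$, let $V_n:\TT\to\RR$ be continuous and piecewise affine, with at most $m$ corners and
\[
|V_n|\le b,\qquad 1\le|V_n'|\le b .
\]
For an amplitude $\alpha>0$ and $t\in[n,n+1)$, we set
\begin{equation}\label{eq:flow}
u(t,x)=\big(0,\alpha V_n(x_1)\big)\ \text{ if $n$ is even},\qquad
u(t,x)=\big(\alpha V_n(x_2),0\big)\ \text{ if $n$ is odd}.
\end{equation}
Up to a rescaling of time, the choice $V_n(x)=-|x-\frac12|$ on $[0,1]$ gives the flow of Elgindi, Liss and Mattingly \cite{ELM}; related maps are studied in \cite{MSW}. For large even integers $\alpha$, it is proved in \cite{ELM} that this flow mixes exponentially when $\nu=0$, and that
\begin{equation}\label{eq:ELM}
\|f(t)\|_{L^2}\le C\e^{-ct/|\log\nu|}\|f(0)\|_{L^2}
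\end{equation}
for small $\nu>0$. Tao and Zworski \cite[Section 1]{TZ} asked whether \eqref{eq:ELM} can be improved to the second bound in \eqref{eq:goal}.

For maps followed by a pulse of noise, such bounds come from the perturbation theory of transfer operators \cite{BKL,DL}. In \eqref{eq:AD}, however, the noise acts during the shearing. A particle within distance $\sqrt\nu$ of a corner feels an average of the two slopes, and this average can vanish. So hyperbolicity is lost precisely at the scale of the diffusion.

We write $P^\nu_{s,t}$ for the solution operator of \eqref{eq:AD} from time $s$ to time $t\ge s$. It is positive, preserves constants and integrals, and is a contraction on every $L^p$. We denote by $L^2_0$ the functions with zero mean, by $\la\cdot,\cdot\ra$ the $L^2$ product, and by $\|\cdot\|_p$ the $L^p$ norm.

\subsection{Persistence of exponential mixing: main results}

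\begin{theorem}[\textbf{Alternating shears, mixing is uniform in $\nu$}]\label{thm1}
Let $u$ be given by \eqref{eq:flow}, with $\alpha\ge32(m+1)$. There are $C,\beta,c>0$, depending only on $m,b,\alpha$, such that for all $\nu\in[0,1]$, all $s\le t$ and all $f$ with zero mean,
\begin{align}
\|P^\nu_{s,t}f\|_{H^{-1}}&\le C\e^{-\beta(t-s)}\|f\|_{H^1},\label{eq:mix}\\
\|P^\nu_{s,t}f-P^0_{s,t}f\|_{H^{-1}}&\le C\nu^c\e^{-\beta(t-s)}\|f\|_{H^1},\label{eq:lim}\\
\|P^\nu_{s,t}f\|_{L^2}&\le C\nu^{-1}\e^{-\beta(t-s)}\|f\|_{L^2}\qquad(\nu>0).\label{eq:gap}
\end{align}
\end{theorem}

The second result concerns the spreading of particles in the plane. Let $B$ be a planar Brownian motion, and let
\begin{equation}\label{eq:SDE}
\mathrm dX_t=u(t,X_t)\dd t+\sqrt{2\nu}\dd B_t .
\end{equation}

\begin{theorem}[\textbf{Alternating shears, residual diffusivity}]\label{thm2}
Let $u$ be given by \eqref{eq:flow}, with $V_n(x)=|x-\frac12|-\frac14$ on $[0,1]$ for all $n$, and $\alpha\ge160$. Let $X_0$ be uniform on $[0,1)^2$ and independent of $B$. For each $\nu\in[0,1]$ there is a number $D(\nu)$ such that
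\[
\lim_{t\to\infty}\frac1{2t}\,\EE\big[(X_t-X_0)\otimes(X_t-X_0)\big]=D(\nu)\,\mathrm I .
\]
Moreover, $D(0)>0$ and $|D(\nu)-D(0)|\le C\nu^c$ for some $C,c>0$.
\end{theorem}

Both theorems come from results on general flows. Let $u:\RR\times\TT^d\to\RR^d$ be measurable and divergence-free, with flow $\phi_{s,t}$. A wave vector $\xi$ at the point $x$ at time $r$ becomes $(D\phi_{r,t}(x))^{-\top}\xi$ at time $t$. We set
\[
\Sigma_{r,T}(x)=\min_{|\xi|=1}\sum_\pm\big|(D\phi_{r,r\pm T}(x))^{-\top}\xi\big|^2,\qquad
q_\nu(t)=\sup_s\|P^\nu_{s,s+t}\|_{L^2_0\to L^2_0},
\]
with $q_\nu(t)=1$ for $t\le0$. We use four conditions.
\begin{itemize}
\item[(R)] \emph{Regularity.} For some $\Lambda\ge1$ and $\theta\in(0,1]$, and all $t,h$, we have $\|u(t)\|_{W^{1,\infty}}\le\Lambda$ and $\|\nabla u(t,\cdot+h)-\nabla u(t,\cdot)\|_1\le\Lambda|h|^\theta$.
\item[(S)] \emph{Stretching in the past or in the future.} For some $C,\gamma>0$, all $r$ and all $T\ge0$, we have $\int_{\TT^d}(1+\Sigma_{r,T})^{-1}\dd x\le C\e^{-\gamma T}$.
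\item[(F)] \emph{Flattening.} For each $\delta\in(0,1)$ there are $L_\delta,\delta'>0$ such that, for all small $\nu$ and all $s$,
\[
P^\nu_{s,s+L_\delta|\log\nu|}=A+E,\qquad\|A\|_{L^1\to L^\infty}\le\nu^{-\delta},\qquad\|E\|_{L^2\to L^2}\le\nu^{\delta'}.
\]
\item[(D)] \emph{Subpolynomial dissipation time.} For each $\eta>0$ there are arbitrarily small $\nu$ with $q_\nu(\nu^{-\eta})\le\frac12$.
\end{itemize}

\begin{theorem}[\textbf{General flows, correlations are stable}]\label{thm3}
Assume \textup{(R)} and \textup{(S)}. There are $C,c>0$ such that for all $0\le\mu\le\nu\le1$ and $s\le t$,
\[
|\la(P^\nu_{s,t}-P^\mu_{s,t})f,g\ra|\le C\nu^c(1+t-s)\|f\|_{W^{1,\infty}}\|g\|_{W^{1,\infty}} .
\]
\end{theorem}

\begin{theorem}[\textbf{General flows, from dissipation to uniform mixing}]\label{thm4}
Assume \textup{(R)}, \textup{(S)}, \textup{(F)} and \textup{(D)}. Then \eqref{eq:mix}--\eqref{eq:gap} hold, with constants depending only on $d$ and on the data in these conditions.
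\end{theorem}

We add some comments on these statements.

\begin{remark}
To our knowledge, Theorem \ref{thm1} gives the first time-periodic Lipschitz flow on a flat torus that mixes exponentially, uniformly in the diffusivity. For a flow of period $2$, it shows that the spectral radius of $P^\nu_{0,2}$ on $L^2_0$ is at most $\e^{-2\beta}$ for every $\nu\in(0,1]$. The theorem covers the flow of \cite{ELM} for all real $\alpha\ge96$, as well as arbitrary changes of profile from one step to the next. Its proof does not use the results of \cite{ELM}.
\end{remark}

\begin{remark}
A negative power of $\nu$ is needed in \eqref{eq:gap}. Indeed, for smooth data the energy dissipated up to time $t$ is $O(\nu\e^{2\Lambda t})$, by Lemma \ref{lem:grad}. Hence the $L^2$ norm stays almost constant for a time of order $|\log\nu|$.
\end{remark}

\begin{remark}
The effective diffusivity is of order $\nu^{-1}$ for a steady shear and of order $\sqrt\nu$ for a steady cellular flow \cite{FP}. A finite positive limit for chaotic time-periodic flows has been observed numerically \cite{BCVV,LXY}. Residual diffusivity was proved for expanding Bernoulli maps with pulses of noise in \cite{IN,CIN}. We know of no earlier proof for an incompressible flow that is periodic in space and time.
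\end{remark}

\begin{remark}
Condition (S) is a quantitative version, in measure, of Ma\~n\'e's quasi-Anosov property \cite{Ma}. Theorem \ref{thm4} does not assume inviscid mixing, but yields it. We do not claim that inviscid exponential mixing alone implies \eqref{eq:goal}. Our examples are Lipschitz but not $C^1$, and the exponents $\beta$ and $c$ are not sharp.
\end{remark}

\subsection{Key ideas}
For two diffusivities $\mu\le\nu$, Duhamel's formula reads
\begin{equation}\label{eq:duhamel}
P^\mu_{s,t}=P^\nu_{s,t}-(\nu-\mu)\int_s^tP^\nu_{r,t}\,\Delta\,P^\mu_{s,r}\dd r .
\end{equation}
Solutions oscillate at scale $\sqrt\nu$, so the second term looks as large as the first one, even for $\mu=\nu/2$. It describes an \emph{echo}: a wave that has reached the diffusive scale at time $r$ and is still visible at time $t$. Under (S), a wave that was not finer in the past becomes much finer in the future, and it is then destroyed. The next proposition makes this precise. We allow a piecewise constant diffusivity $\kappa(t)$ in \eqref{eq:AD}, and we write $P^\kappa_{s,t}$ for the solution operator.

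\begin{proposition}\label{prop:echo}
Assume \textup{(R)} and \textup{(S)}. There are $C,c_1>0$ and $0<a\le1/(4\Lambda)$ with the following property. If $0<\mu\le\kappa(t)\le\nu\le\frac12$ for all $t$, and $T_0=1+a|\log\nu|$, then for all $r$,
\[
\mu\,\big\|P^\kappa_{r,r+T_0}\,\Delta\,P^\kappa_{r-T_0,r}\big\|_{L^\infty\to L^1}\le C\nu^{c_1}.
\]
\end{proposition}

For the proof we follow the idea of \cite{CDG}. One starts from vector fields that commute with the inviscid equation, modifies them according to the viscosity, and pays for the remaining commutators with a time-weighted energy estimate. In our case the inviscid fields are the columns of the Jacobian of the flow. They are discontinuous, so their commutator with $\Delta$ is useless. We replace them by the Jacobian of the flow of $u$ mollified at scale $\nu^{1/4}$, and we use them only for a time $a|\log\nu|$. One family of fields is applied to the solution, and a second one to the solution of the adjoint equation. By (S), the two families together span every direction with small coefficients. An integration by parts then places each field on the function that it controls. This is done in Section \ref{sec:echo}.

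Proposition \ref{prop:echo} says nothing about data concentrated on a very small set, such as a neighbourhood of a corner. Condition (F) removes this obstruction and upgrades the estimate to $L^2$. Formula \eqref{eq:duhamel} then becomes a Volterra inequality between $q_\mu$ and $q_\nu$, with a small kernel, as long as $\nu^{1+\eta}\le\mu\le\nu$. In Section \ref{sec:volterra} we show that the decay rate survives the iteration of this inequality. It is thus enough to know a poor rate for a single small diffusivity, and this is the role of (D).

It remains to check the conditions for our model.

\begin{proposition}\label{prop:shear}
If $\alpha\ge32(m+1)$, the flow \eqref{eq:flow} satisfies \textup{(R)}, \textup{(S)}, \textup{(F)} and \textup{(D)}, with data depending only on $m,b,\alpha$.
\end{proposition}

This is proved in Section \ref{sec:shear}, by means of a growth lemma for random segments. The pieces are assembled in Section \ref{sec:proofs}.

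\section{Volterra inequalities}\label{sec:volterra}

A \emph{profile} is a non-increasing function $q:\RR\to[0,1]$ that equals $1$ on $(-\infty,0]$. For $\beta>0$ we set $I_\beta(q)=\int_\RR\e^{\beta t}q(t)\dd t$. By monotonicity,
\begin{equation}\label{eq:pointwise}
q(t)\le\beta I_\beta(q)\,\e^{-\beta t}.
\end{equation}
We consider pairs of profiles related by
\begin{equation}\label{eq:volterra}
p(t)\le q(t-2T)+\eps\int_T^{t-T}q(t-r-2T)\,p(r-T)\dd r,\qquad t>2T .
\end{equation}
As in the classical theory of Volterra equations, a small kernel is handled in a weighted $L^1$ norm.

\begin{lemma}\label{lem:volterra}
If \eqref{eq:volterra} holds and $\eps\,\e^{3\beta T}I_\beta(q)\le\frac12$, then $I_\beta(p)\le2\e^{2\beta T}I_\beta(q)$.
\end{lemma}

\begin{proof}
For $t\le2T$ we have $p(t)\le1=q(t-2T)$. The integral $I^R=\int_{-\infty}^R\e^{\beta t}p(t)\dd t$ is finite. Multiplying \eqref{eq:volterra} by $\e^{\beta t}=\e^{3\beta T}\e^{\beta(t-r-2T)}\e^{\beta(r-T)}$ and integrating, we get
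\[
I^R\le\e^{2\beta T}I_\beta(q)+\eps\,\e^{3\beta T}I_\beta(q)\,I^R .
\]
We absorb the last term and let $R\to\infty$.
\end{proof}

The delay $T$ costs a prefactor, but it does not change the rate $\beta$. This allows us to iterate.

\begin{proposition}\label{prop:iterate}
Let $(q_\nu)_{\nu>0}$ be profiles, $0<\eta\le\frac12$ and $L>0$. Assume the following.
\begin{itemize}
\item[(i)] For all small $\nu$ and all $\mu\in[\nu^{1+\eta},\nu]$, the pair $(p,q)=(q_\mu,q_\nu)$ satisfies \eqref{eq:volterra} with $T=L|\log\nu|$ and $\eps=\nu^{3\eta}$.
\item[(ii)] There are arbitrarily small $\nu$ such that $q_\nu(t)\le2^{1-t/\tau}$ for $t\ge0$, where $\tau=\nu^{-\eta/2}$.
\end{itemize}
Then there are $\beta,\nu_0>0$ such that $q_\nu(t)\le\nu^{-1}\e^{-\beta t}$ for all $\nu\le\nu_0$.
\end{proposition}

\begin{proof}
Take $\nu_0$ as in (ii), and let $\tau=\nu_0^{-\eta/2}$ and $\beta=1/(2\tau)$. We choose $\nu_0$ so small that (i) holds for $\nu\le\nu_0$ and
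\[
\beta\le\min\Big(1,\frac{\eta^2}{4L}\Big),\qquad13\tau\le\nu_0^{-\eta},\qquad\nu_0^{\eta^2/2}\le\frac12 .
\]
Then $I_\beta(q_{\nu_0})\le2\tau+2\tau/(\log2-\frac12)\le13\tau\le\nu_0^{-\eta}$.

Set $\nu_{n+1}=\nu_n^{1+\eta}$, and suppose that $I_\beta(q_{\nu_n})\le\nu_n^{-\eta}$. With $T=L|\log\nu_n|$ we have $\e^{\beta T}\le\nu_n^{-\eta^2/4}$, so that
\[
\nu_n^{3\eta}\,\e^{3\beta T}I_\beta(q_{\nu_n})\le\nu_n^{\eta}\le\tfrac12 .
\]
For every $\mu\in[\nu_{n+1},\nu_n]$, Lemma \ref{lem:volterra} gives
\[
I_\beta(q_\mu)\le2\nu_n^{-\eta^2/2-\eta}\le\nu_{n+1}^{-\eta}.
\]
The case $\mu=\nu_{n+1}$ closes the induction. Finally, $\nu_{n+1}^{-\eta}\le\mu^{-\eta(1+\eta)}\le\mu^{-1}$, and we conclude by \eqref{eq:pointwise}.
\end{proof}

\section{Alternating shear flows}\label{sec:shear}

In this section we prove Proposition \ref{prop:shear}. Constants depend only on $m,b,\alpha$. Condition (R) holds with $\theta=1$, because $V_n'$ is bounded and has at most $m$ jumps.

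\subsection{Stretching in the inviscid case}
For almost every initial point, an even step acts on wave vectors by $(\xi_1,\xi_2)\mapsto(\xi_1-k\xi_2,\xi_2)$, and an odd step by $(\xi_1,\xi_2)\mapsto(\xi_1,\xi_2-k\xi_1)$. In both cases $|k|\ge\alpha\ge3$.

Let $r$ be an even integer. If $|\xi_2|\ge|\xi_1|$, the next step at least doubles $\max(|\xi_1|,|\xi_2|)$ and makes the first component the larger one. The argument therefore repeats at every later step. If $|\xi_1|\ge|\xi_2|$, the same reasoning applies backward in time, starting with the inverse of an odd step. Odd $r$ are treated by exchanging the coordinates, and fractions of a step change lengths by a bounded factor. Hence $\Sigma_{r,T}\ge c\,4^T$ almost everywhere, which gives (S).

\subsection{Growth of random segments}
Let $\sigma=\sqrt{2\nu}$. The operator $P^\nu_{s,t}$ transports laws along \eqref{eq:SDE}. During an even step with profile $V$, the point $x$ is sent to
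\begin{equation}\label{eq:step}
\Phi(x)=\Big(x_1+\sigma B^1_1,\ x_2+\alpha\int_0^1V(x_1+\sigma B^1_t)\dd t+\sigma B^2_1\Big),
\end{equation}
where $B^1,B^2$ are independent Brownian motions. We decompose the law of the process along segments, in the manner of the growth lemmas and standard pairs of hyperbolic dynamics \cite{Ch,Do}.

A \emph{horizontal segment} $W$ is a path $[0,l]\ni y\mapsto z+(y,ky)\in\TT^2$ with $|k|\le\frac12$. We write $|W|=l$, and we let $\lambda_W$ be the image of the uniform probability on $[0,l]$. The case $l=0$ corresponds to a point. \emph{Vertical segments} are defined by exchanging the coordinates.

Let $K=16m$. For an even step, we associate with a horizontal segment $W$ a random vertical segment $W'$.

\smallskip
\emph{Short segments: $|W|<K\sigma$.} Let $\varphi$ be the standard Gaussian density. Since $\varphi(x)=\int_{|x|}^\infty\rho\,\varphi(\rho)\dd\rho$, the variable $B^2_1$ has the law of $RU$, where $U$ is uniform on $[-1,1]$ and $R>0$ is independent of $U$, with density $2\rho^2\varphi(\rho)$. We draw a point $x$ from $\lambda_W$, the path $B^1$, and $R$. We let $W'$ be the segment described by \eqref{eq:step} as $U$ varies. Thus $|W'|=2\sigma R$.

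\smallskip
\emph{Long segments: $l=|W|\ge K\sigma$.} We draw $B^1$ and $B^2$, and set $M=\sup_{[0,1]}|B^1|$. By Doob's inequality, $\EE M\le2$. Call $y\in[0,l]$ \emph{bad} if $z_1+y$ is within distance $\sigma M$ of a corner of $V$. The bad set has measure at most $2m\sigma M(l+1)$, and its complement consists of at most $(m+1)(l+1)$ intervals $I_j$.

On each $I_j$ the map $\Phi$ is affine, and it sends the direction $(1,k)$ to $(1,k+\alpha V')$. So the image of $I_j$ is a vertical segment of length at least $\alpha|I_j|/2$. We now draw $y$ uniformly in $[0,l]$. If $y\in I_j$, we let $W'$ be the image of $I_j$. If $y$ is bad, we let $W'$ be the image of the single point with parameter $y$.

\smallskip
In both cases, $\EE\lambda_{W'}$ is the law obtained from $\lambda_W$ after one step. Odd steps are symmetric. Starting from a point $x$ at an integer time $s$, we obtain a Markov chain $W_n$ of segments, alternately horizontal and vertical, with $\EE_x\lambda_{W_n}=P^\nu_{s,s+n}\delta_x$.

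\begin{lemma}\label{lem:growth}
There are $L,C,p_1>0$ such that for all small $\nu$, all $x$ and all $n\ge L|\log\nu|$,
\[
\PP_x(|W_n|<\eps)\le C\eps^{1/2}\quad\text{for }\eps\ge K\sigma,\qquad\PP_x(|W_n|\ge2)\ge p_1 .
\]
\end{lemma}

\begin{proof}
Let $\cL(W)=\max(|W|,K\sigma)^{-1/2}$ and $p_0=\PP(R\ge2K)>0$. If $W$ is short, then $\cL(W)$ is the maximal value of $\cL$, and this value is at least halved when $R\ge2K$. Hence
\[
\EE\cL(W')\le(1-p_0/2)\,\cL(W).
\]
If $W$ is long, the bad points contribute to $\EE\cL(W')$ at most
\[
\frac{4m\sigma(l+1)}{l}\,(K\sigma)^{-1/2}\le\frac{4m}{K}\,l^{-1/2}+4m\sqrt{\frac\sigma K}=\frac14\,l^{-1/2}+\sqrt{m\sigma}.
\]
By the Cauchy--Schwarz inequality, the intervals contribute at most
\[
\EE\sum_j\frac{|I_j|}l\Big(\frac{\alpha|I_j|}2\Big)^{-1/2}\le\sqrt{\frac{2(m+1)}\alpha}\,\sqrt{\frac{l+1}l}\le\frac14\big(l^{-1/2}+1\big).
\]
For small $\nu$ we thus have $\EE\cL(W')\le(1-p_0/2)\cL(W)+1$ in both cases. By iteration,
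\[
\EE_x\cL(W_n)\le(1-p_0/2)^n\sigma^{-1/2}+2/p_0\le C\qquad\text{for }n\ge L|\log\nu| .
\]
Markov's inequality gives the first bound.

In particular, there is $\eps_0\in(0,1]$ such that $\PP_x(|W_n|\ge\eps_0)\ge\frac12$. Let $l=|W|\ge\eps_0$. With probability at least $\frac12$ we have $M\le4$, and then the bad set has measure at most $l/2$ if $\nu$ is small. The intervals shorter than $l/(4(m+1)(l+1))$ have total length at most $l/4$. So, with probability at least $\frac18$,
\[
|W'|\ge\frac{\alpha l}{8(m+1)(l+1)}\ge\frac{4l}{l+1}\ge2\min(l,1).
\]
If $2^j\eps_0\ge2$, it follows that $\PP_x(|W_{n+j}|\ge2)\ge\frac12\,8^{-j}$. We conclude by increasing $L$.
\end{proof}

\subsection{Control on the kernel}
We first record how a horizontal segment $W$ meets a vertical segment $W'$. Let $\pi_{W,W'}$ be the law on $\TT^2$ of $z-z'$, where $z$ and $z'$ are independent, with laws $\lambda_W$ and $\lambda_{W'}$. We claim that its density satisfies
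\begin{equation}\label{eq:cross}
\pi_{W,W'}\le2\eps^{-2}\ \text{ if }|W|,|W'|\ge\eps\text{ and }\eps\le\tfrac14,\qquad
\pi_{W,W'}\ge\tfrac1{20}\ \text{ if }|W|,|W'|\ge2 .
\end{equation}
Indeed, $\pi_{W,W'}$ is the projection of the uniform law on a parallelogram, which is a translate of the image of $[0,|W|]\times[0,|W'|]$ by the matrix
\[
N=\begin{pmatrix}1&-k'\\k&-1\end{pmatrix},\qquad|k|,|k'|\le\tfrac12 .
\]
We have $\frac34\le|\det N|\le\frac54$. For the maximum norm, $\|N\|\le\frac32$ and $\|N^{-1}\|\le2$. After cutting the segments into equal parts, we may assume that their lengths lie in $[\eps,2\eps]$ for the first claim, and in $[2,4]$ for the second. In the first case the parallelogram projects injectively to $\TT^2$. In the second case it contains a unit square. This proves \eqref{eq:cross}.

Now fix integers $r$ and $n\ge L|\log\nu|$, and write $P=P^\nu_{r-n,r}$ and $P'=P^\nu_{r,r+n}$. The adjoint $P'^*$ is the solution operator of the reversed flow, which is of the same type. Let $W_n$ and $W'_n$ be the chains associated with $P$ and $P'^*$. Their last steps are shears in different directions, so one of the two segments is horizontal and the other is vertical. For $\eps\ge K\sigma$, define
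\[
Gf=\int f(x)\,\EE_x\big[\lambda_{W_n}\mathbf1_{|W_n|\ge\eps}\big]\dd x,
\]
and define $G'$ in the same way from $W'_n$. For $f\ge0$ we have $0\le Gf\le Pf$ and $0\le G'f\le P'^*f$ as measures. So $G$ and $G'$ are positive contractions on every $L^p$.

Let $f,g\ge0$ be bounded. The function $h\mapsto\la Gf(\cdot+h),G'g\ra$ is continuous, and it is the density of a superposition of the laws $\pi_{W,W'}$. The total mass of this superposition is at most $\|f\|_1\|g\|_1$, and for $\eps=2$ it is at least $p_1^2\|f\|_1\|g\|_1$. We apply \eqref{eq:cross} and evaluate at $h=0$:
\begin{equation}\label{eq:kernel}
\la Gf,G'g\ra\le2\eps^{-2}\|f\|_1\|g\|_1\ \text{ if }\eps\le\tfrac14,\qquad
\la Gf,G'g\ra\ge\frac{p_1^2}{20}\|f\|_1\|g\|_1\ \text{ if }\eps=2 .
\end{equation}

\begin{proof}[Proof of \textup{(F)}]
Take $\eps=\nu^{\delta/3}$, which lies in $[K\sigma,\frac14]$ for small $\nu$, and let $A=G'^*G$. By \eqref{eq:kernel}, $\|A\|_{L^1\to L^\infty}\le2\eps^{-2}\le\nu^{-\delta}$. The remainder is
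\[
E=P'P-A=P'(P-G)+(P'^*-G')^*G .
\]
By Lemma \ref{lem:growth}, the positive operators $P-G$ and $P'^*-G'$ have norm at most $C\eps^{1/2}$ on $L^1$. They have norm at most $1$ on $L^\infty$. By interpolation, $\|E\|_{L^2\to L^2}\le C\eps^{1/4}\le\nu^{\delta/13}$ for small $\nu$. These bounds are preserved under composition with further solution operators. They therefore hold on every time interval of length $3L|\log\nu|$.
\end{proof}

\begin{proof}[Proof of \textup{(D)}]
Take $\eps=2$ and $c_0=p_1^2/20$, and let $\Pi f=\int f$. By \eqref{eq:kernel}, the operator $P'P-c_0\Pi$ is positive. Its norms on $L^1$ and $L^\infty$ are then $1-c_0$, so its norm on $L^2$ is at most $1-c_0$. Hence $q_\nu(3L|\log\nu|)\le1-c_0$. Since $q_\nu$ is submultiplicative, we get $q_\nu(C|\log\nu|)\le\frac12$, which implies (D).
\end{proof}

This last step recovers \eqref{eq:ELM}, whose proof in \cite{ELM} also relies on the stochastic flow and on its hyperbolicity.

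\section{Echo estimates for advection-diffusion}\label{sec:echo}

We now work on $\TT^d$ under (R) and (S), with a piecewise constant diffusivity $\mu\le\kappa(t)\le\nu\le\frac12$. The adjoint equation is the equation for the time-reversed flow, which also satisfies (R) and (S). So each estimate below has a backward version.

\subsection{Time-weighted estimate for the gradient}
The first bound is obtained by Bernstein's classical method.

\begin{lemma}\label{lem:grad}
For $p\in\{2,\infty\}$,
\[
\|\nabla P^\kappa_{s,t}f\|_\infty\le\e^{\Lambda(t-s)}\|\nabla f\|_\infty\quad(t\ge s),\qquad
\|\nabla P^\kappa_{s,t}f\|_p\le C\mu^{-1/2}\|f\|_p\quad(t\ge s+1).
\]
\end{lemma}

\begin{proof}
By approximation we may assume that $u$ and $f$ are smooth. With $\mathcal T=\partial_t+u\cdot\nabla-\kappa\Delta$, the solution satisfies
\[
\mathcal T|f|^2=-2\kappa|\nabla f|^2,\qquad\mathcal T|\nabla f|^2\le2\Lambda|\nabla f|^2 .
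\]
The maximum principle gives the first bound. Moreover,
\[
\mathcal T\Big(|f|^2+2\mu(t-s)\e^{-2\Lambda(t-s)}|\nabla f|^2\Big)\le0 .
\]
The second bound for $t=s+1$ follows by the maximum principle if $p=\infty$, and by integration in $x$ if $p=2$. For larger $t$, we start from time $t-1$.
\end{proof}

\subsection{Estimate for vector fields}
Set
\[
\ell=\nu^{1/4},\qquad T=a|\log\nu| .
\]
Let $v$ be the mollification of $u$ at scale $\ell$, and let $\psi_{s,t}$ be its flow. The estimates we need on $v$ and $\psi$ are collected in Appendix \ref{app}. They contain factors $\e^{CT}$, with $C$ depending only on $d$ and (R). Only finitely many such factors occur below. We fix $a\le1/(4\Lambda)$ so small that each of them satisfies
\begin{equation}\label{eq:a}
(1+T)\e^{CT}\le C'\nu^{-\theta/16}.
\end{equation}
The \emph{viscosity-adapted vector fields} at time $r$ are the columns of the matrices
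\[
Z_\pm(x)=\big(D\psi_{r,r\pm T}(x)\big)^{-1}.
\]

\begin{lemma}\label{lem:field}
Let $f$ be a solution on $[r-T,r]$ with $\|\nabla f(t)\|_\infty\le N$ on this interval. Then
\[
\|Z_-^\top\nabla f(r)\|_2\le CN .
\]
The same holds with $Z_+$ for solutions of the adjoint equation on $[r,r+T]$.
\end{lemma}

\begin{proof}
Let $Z(t,x)$ be a column of $(D\psi_{t,r-T}(x))^{-1}$. It is a constant unit vector at time $r-T$, and it is a column of $Z_-$ at time $r$. In between, it solves
\[
\partial_tZ+v\cdot\nabla Z=Z\cdot\nabla v .
\]
Let $w=Z\cdot\nabla f$. We differentiate the equation for $f$ and use the identity
\[
Z\cdot\nabla\Delta f=\Delta w+\Delta Z\cdot\nabla f-2\sum_k\partial_k(\partial_kZ\cdot\nabla f).
\]
This gives
\begin{equation}\label{eq:w}
\partial_tw+u\cdot\nabla w-\kappa\Delta w=\mathcal R\cdot\nabla f-2\kappa\sum_k\partial_k(\partial_kZ\cdot\nabla f),
\end{equation}
where
\[
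\mathcal R=(u-v)\cdot\nabla Z-Z\cdot\nabla(u-v)+\kappa\Delta Z .
\]
Since $f\in L^2_tH^2_x$ by parabolic regularity, we may test \eqref{eq:w} with $w$. After an integration by parts in the last term, Young's inequality yields
\[
\frac{\mathrm d}{\mathrm dt}\|w\|_2^2\le2N\|\mathcal R\|_2\|w\|_2+C\nu N^2\|\nabla Z\|_\infty^2 .
\]
By Lemma \ref{lem:app} and \eqref{eq:a},
\[
T\|\mathcal R\|_2\le CT\e^{CT}\big(\ell^{\theta/2}+\nu\ell^{-2}\big)\le C,\qquad
T\nu\|\nabla Z\|_\infty^2\le CT\e^{CT}\nu\ell^{-2}\le C .
\]
Also $\|w(r-T)\|_2\le N$. Hence $S=\sup_{[r-T,r]}\|w\|_2$ satisfies $S^2\le CN^2+CNS$, and so $S\le CN$.
\end{proof}

\subsection{Echo estimate for bounded data}

\begin{proof}[Proof of Proposition \ref{prop:echo}]
Let $\|f_0\|_\infty,\|g_0\|_\infty\le1$. Recalling that $T_0=T+1$, we set
\[
f=P^\kappa_{r-T_0,r}f_0,\qquad g=(P^\kappa_{r,r+T_0})^*g_0 .
\]
We must bound $\mu\int\nabla f\cdot\nabla g$. By Lemmas \ref{lem:grad} and \ref{lem:field},
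\begin{equation}\label{eq:bounds}
\|\nabla f\|_\infty+\|\nabla g\|_\infty+\|Z_-^\top\nabla f\|_2+\|Z_+^\top\nabla g\|_2\le C\mu^{-1/2}.
\end{equation}
We introduce
\[
\Gamma=\mathrm I+Z_-Z_-^\top+Z_+Z_+^\top,\qquad\omega=\|\Gamma^{-1}\|^{1/2}\le1,\qquad Q=\Gamma^{-1}Z_+Z_+^\top .
\]

We first show that $\omega$ is small in $L^2$. We have $\omega^2=(1+\varsigma^2)^{-1}$, where $\varsigma$ is the smallest singular value of the map $\xi\mapsto(Z_-^\top\xi,Z_+^\top\xi)$. Thus $\omega^2$ is a Lipschitz function of $(Z_-,Z_+)$. If $\psi$ is replaced by $\phi$, it becomes $(1+\Sigma_{r,T})^{-1}$. By (S), Lemma \ref{lem:app} and \eqref{eq:a},
\begin{equation}\label{eq:omega}
\|\omega\|_2^2\le C\e^{-\gamma T}+C\e^{CT}\ell^{\theta/2}\le C\nu^{2c_1},\qquad2c_1=\min(a\gamma,\theta/16).
\end{equation}

Next, $Z_\pm Z_\pm^\top\le\Gamma$ implies $\|\Gamma^{-1/2}Z_\pm\|\le1$, and hence $\|\Gamma^{-1}Z_\pm\|\le\omega$. As $\mathrm I-Q=\Gamma^{-1}(\mathrm I+Z_-Z_-^\top)$, we obtain the pointwise bounds
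\begin{equation}\label{eq:Q}
|(\mathrm I-Q)\nabla f|\le\omega\big(|\nabla f|+|Z_-^\top\nabla f|\big),\qquad|Q\nabla g|\le\omega\,|Z_+^\top\nabla g| .
\end{equation}

It remains to move $Q$ from $f$ to $g$. Using $\partial_kf\,\partial_jg-\partial_jf\,\partial_kg=\partial_k(f\partial_jg)-\partial_j(f\partial_kg)$, we find
\[
\int\nabla f\cdot\nabla g=\int(\mathrm I-Q)\nabla f\cdot\nabla g+\int\nabla f\cdot Q\nabla g
+\sum_{j,k}\int f\big(\partial_jQ_{jk}\,\partial_kg-\partial_kQ_{jk}\,\partial_jg\big).
\]
By \eqref{eq:bounds}--\eqref{eq:Q}, the first two terms on the right are at most $C\mu^{-1}\nu^{c_1}$. Since $\|\Gamma^{-1}\|\le1$, Lemma \ref{lem:app} gives $\|\nabla Q\|_\infty\le C\e^{CT}\ell^{-1}$. The last term is therefore at most
\[
C\e^{CT}\ell^{-1}\mu^{-1/2}\le C\mu^{-1}\e^{CT}\nu^{1/4}\le C\mu^{-1}\nu^{1/8}.
\]
As $c_1\le\frac18$, the proof is complete.
\end{proof}

\subsection{Echo estimate in $L^2$}

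\begin{proposition}\label{prop:echo2}
Assume \textup{(R)}, \textup{(S)} and \textup{(F)}. There are $C,L>0$ and $c_2\in(0,1)$ with the following property. Let $\nu$ be small, $\mu\in[\nu^2,\nu]$ and $T_1=L|\log\nu|$. Suppose that $\kappa$ takes only the values $\mu$ and $\nu$, and has at most one jump in each of the intervals $(r-T_1,r)$ and $(r,r+T_1)$. Then
\[
\mu\,\big\|P^\kappa_{r,r+T_1}\,\Delta\,P^\kappa_{r-T_1,r}\big\|_{L^2\to L^2}\le C\nu^{c_2}.
\]
\end{proposition}

\begin{proof}
We use (F) with $\delta=c_1/8$, and take $L=a+1+4L_\delta$. For small $\nu$, each of the intervals $[r-T_1,r-T_0]$ and $[r+T_0,r+T_1]$ has length at least $4L_\delta|\log\nu|$. So it contains a subinterval of length $2L_\delta|\log\nu|$ on which $\kappa$ is constant.

Since $|\log\mu|\le2|\log\nu|$, condition (F) applies on these two subintervals. Their solution operators can be written $P_\pm=A_\pm+E_\pm$, with
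\[
\|A_\pm\|_{L^1\to L^\infty}\le\nu^{-2\delta},\qquad\|E_\pm\|_{L^2\to L^2}\le\nu^{\delta'},\qquad\|A_\pm\|_{L^2\to L^2}\le2 .
\]
Up to composition with contractions, the operator to be estimated is $P_+\cE P_-$, where
\[
\cE=\mu P^\kappa_{r,t_+}\Delta P^\kappa_{t_-,r},\qquad t_-\le r-T_0,\quad t_+\ge r+T_0 .
\]
Proposition \ref{prop:echo} gives $\|\cE\|_{L^\infty\to L^1}\le C\nu^{c_1}$, and Lemma \ref{lem:grad} gives $\|\cE\|_{L^2\to L^2}\le C$. We expand
\[
P_+\cE P_-=A_+\cE A_-+E_+\cE P_-+A_+\cE E_- .
\]
The first term has norm at most $C\nu^{c_1-4\delta}=C\nu^{c_1/2}$ from $L^1$ to $L^\infty$, and hence on $L^2$. The other two have norm at most $C\nu^{\delta'}$ on $L^2$.
\end{proof}

\section{Proof of uniform mixing and residual diffusivity}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm3}}
We may assume that $\nu\le\frac12$ and that $f,g$ have norm one in $W^{1,\infty}$. Let first $\mu\in[\nu/2,\nu]$. With $f(r)=P^\mu_{s,r}f$ and $g(r)=(P^\nu_{r,t})^*g$, formula \eqref{eq:duhamel} reads
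\[
\la(P^\mu_{s,t}-P^\nu_{s,t})f,g\ra=(\nu-\mu)\int_s^t\la\nabla f(r),\nabla g(r)\ra\dd r .
\]
If $s+T_0\le r\le t-T_0$, we apply Proposition \ref{prop:echo} with $\kappa=\mu$ before time $r$ and $\kappa=\nu$ afterwards. This gives $(\nu-\mu)|\la\nabla f(r),\nabla g(r)\ra|\le C\nu^{c_1}$.

For the other values of $r$ we use Lemma \ref{lem:grad}. Both gradients are at most $C\nu^{-1/2}$, and one of them is at most $\e^{\Lambda T_0}\le C\nu^{-1/4}$. The same quantity is then at most $C\nu^{1/4}$.

This proves the theorem for $\mu\in[\nu/2,\nu]$, with $c=c_1$. Summing over the diffusivities $2^{-j}\nu$ gives it for all $\mu>0$. Finally, the energy estimate
\[
\frac{\mathrm d}{\mathrm dt}\|P^\mu_{s,t}f-P^0_{s,t}f\|_2^2\le\frac\mu2\|\nabla P^0_{s,t}f\|_2^2
\]
allows us to let $\mu\to0$.\qed

\subsection{Proof of Theorems \ref{thm4} and \ref{thm1}}
By Proposition \ref{prop:shear}, it is enough to prove Theorem \ref{thm4}. We start with \eqref{eq:gap}.

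Let $\eta=c_2/5$, let $\nu$ be small, and let $\mu\in[\nu^{1+\eta},\nu]$. Take $T_1=L|\log\nu|$ as in Proposition \ref{prop:echo2}. For $t-s>2T_1$, set $s'=s+T_1$ and $t'=t-T_1$. We apply \eqref{eq:duhamel} on the interval $[s',t']$ only:
\[
P^\mu_{s,t}=P^\mu_{t',t}P^\nu_{s',t'}P^\mu_{s,s'}-(\nu-\mu)\int_{s'}^{t'}P^\kappa_{r,t}\,\Delta\,P^\kappa_{s,r}\dd r .
\]
Here $\kappa$ depends on $r$: it equals $\nu$ on $[r,t']$ and $\mu$ elsewhere. On $L^2_0$, the first term has norm at most $q_\nu(t-s-2T_1)$. We factor the integrand as
\[
P^\kappa_{r+T_1,t}\ \big(P^\kappa_{r,r+T_1}\,\Delta\,P^\kappa_{r-T_1,r}\big)\ P^\mu_{s,r-T_1}.
\]
All three factors preserve $L^2_0$. The left one has norm at most $q_\nu(t'-r-T_1)$, and the right one has norm at most $q_\mu(r-s-T_1)$. By Proposition \ref{prop:echo2}, the middle one, multiplied by $\nu-\mu$, has norm at most
\[
C\nu^{c_2}\,\nu/\mu\le C\nu^{4\eta}\le\nu^{3\eta}.
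\]
Taking the supremum over $s$, with $t-s$ fixed, we obtain assumption (i) of Proposition \ref{prop:iterate}. Assumption (ii) follows from (D), because $q_\nu$ is submultiplicative.

Hence $q_\nu(t)\le\nu^{-1}\e^{-\beta t}$ for $\nu\le\nu_0$. For $\nu\ge\nu_0$, Poincar\'e's inequality gives $q_\nu(t)\le\e^{-4\pi^2\nu_0t}$. After decreasing $\beta$, this proves \eqref{eq:gap}.

We turn to the mixing estimates. Let $f,g$ have zero mean and norm one in $W^{1,\infty}$. Set $\tau=t-s$ and $\nu_1=\e^{-\beta\tau/2}$. If $\nu\ge\nu_1$, then \eqref{eq:gap} gives $|\la P^\nu_{s,t}f,g\ra|\le C\e^{-\beta\tau/2}$. If $0\le\nu<\nu_1$, we compare with the diffusivity $\nu_1$ by Theorem \ref{thm3}:
\[
|\la P^\nu_{s,t}f,g\ra|\le C\e^{-\beta\tau/2}+C(1+\tau)\nu_1^{c}.
\]
In both cases $|\la P^\nu_{s,t}f,g\ra|\le C\e^{-\beta'\tau}$, for some $\beta'>0$ independent of $\nu$. Taking the geometric mean with the bound of Theorem \ref{thm3}, we also get
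\[
|\la(P^\nu_{s,t}-P^0_{s,t})f,g\ra|\le C\nu^{c/2}\e^{-\beta'\tau/4}.
\]
Since $H^{d+1}\subset W^{1,\infty}$, these are bounds from $H^{d+1}$ to $H^{-d-1}$. Interpolation with the trivial bounds on $L^2$ yields \eqref{eq:mix} and \eqref{eq:lim}, with smaller exponents.\qed

\subsection{Proof of Theorem \ref{thm2}}
The field $u$ has period $2$ in time and zero mean in space. For each realization of $B$, the flow of \eqref{eq:SDE} preserves the Lebesgue measure on $\TT^2$. So, conditionally on $B$, the projection of $X_s$ to $\TT^2$ is uniform, and $\EE[B_t\otimes u(s,X_s)]=0$. For a unit vector $e$ it follows that
\[
\EE\big(e\cdot(X_t-X_0)\big)^2=2\nu t+2\int_0^t\!\!\int_s^tC^\nu_e(s,r)\dd r\dd s,\qquad
C^\nu_e(s,r)=\big\la P^\nu_{s,r}(e\cdot u(s)),e\cdot u(r)\big\ra .
\]
By \eqref{eq:mix}, we have $|C^\nu_e(s,r)|\le C\e^{-\beta(r-s)}$. Periodicity in time then gives
\begin{equation}\label{eq:GK}
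\EE\big(e\cdot(X_t-X_0)\big)^2=2tD_e(\nu)+O(1),\qquad D_e(\nu)=\nu+\frac12\int_0^2\!\!\int_s^\infty C^\nu_e(s,r)\dd r\dd s .
\end{equation}
By \eqref{eq:lim}, $|D_e(\nu)-D_e(0)|\le C\nu^c$, where we may assume $c\le1$.

The profile $V=V_n$ is even, and $V(x+\frac12)=-V(x)$. So the flow is invariant under $(x_1,x_2)\mapsto(-x_1,x_2+\frac12)$. It is also invariant under the exchange of the coordinates, combined with a unit shift in time. The quadratic form $e\mapsto D_e(\nu)$ inherits these symmetries. Hence it is a constant $D(\nu)\ge0$ on the unit circle.

Suppose that $D(0)=0$. Let $\Psi=\phi_{0,2}$, seen as a map of $\RR^2$, and let $h(x)=\Psi_1(x)-x_1$, which is $\ZZ^2$-periodic. By \eqref{eq:GK}, the sums $S_n=\sum_{j<n}h\circ\Psi^j$ are bounded in $L^2(\TT^2)$. We use the classical coboundary argument \cite{Le}. Let $\zeta$ be a weak limit point of the averages $\frac1N\sum_{n<N}S_n$. Since $S_n-S_n\circ\Psi=h-h\circ\Psi^n$ and $S_N/N\to0$, we obtain $\zeta-\zeta\circ\Psi=h$.

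The function $F(x)=\exp\big(i\pi(x_1+\zeta(x))\big)$ is thus invariant under $\Psi$. It has modulus one, is $2\ZZ^2$-periodic, and changes sign under $x_1\mapsto x_1+1$. So it has zero mean on $(\RR/2\ZZ)^2$.

After rescaling to the unit torus, the flow on $(\RR/2\ZZ)^2$ is of the form \eqref{eq:flow}, with $m=4$ and the same $\alpha\ge160$. By Theorem \ref{thm1} and density, every function of $L^2_0$ tends weakly to zero under this flow. This contradicts the invariance of $F$. Hence $D(0)>0$.\qed

\appendix
\section{Reminders on mollified flows}\label{app}

Let $\rho$ be a smooth, even, compactly supported probability density. We write $u_\ell=u*\rho_\ell$ for the mollification in space at scale $\ell\in(0,1]$.

\begin{lemma}\label{lem:app}
Assume \textup{(R)}. Let $v=u_\ell$, with flow $\psi$. For $|t-s|\le T$ and $k\in\{0,1,2\}$,
\begin{align*}
\ell^{-1}\|u-v\|_2+\|\nabla(u-v)\|_2&\le C\ell^{\theta/2},\\
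\|\nabla^k(D\psi_{s,t})^{-1}\|_\infty&\le C\e^{CT}\ell^{-k},\\
\|(D\psi_{s,t})^{-1}-(D\phi_{s,t})^{-1}\|_1&\le C\e^{CT}\ell^{\theta/2}.
\end{align*}
\end{lemma}

\begin{proof}
Since $\rho$ is even,
\[
v(x)-u(x)=\int\rho_\ell(h)\big[u(x-h)-u(x)+h\cdot\nabla u(x)\big]\dd h .
\]
By (R), the functions $\ell^{-1}(u-v)$ and $\nabla(u-v)$ are $O(\ell^\theta)$ in $L^1$ and $O(1)$ in $L^\infty$. This gives the first bound.

The second bound follows by differentiating the equation for $\psi$ up to three times. We use $\|\nabla^{k+1}v\|_\infty\le C\ell^{-k}$ and Gronwall's lemma.

For the third bound, note that $\phi$ and $\psi$ preserve the Lebesgue measure and that $\|\phi_{s,t}-\psi_{s,t}\|_\infty\le C\e^{CT}\ell$. With $\ell'=\ell^{1/2}$, we get
\[
\|Du\circ\phi-Dv\circ\psi\|_1\le\|Du-Du_{\ell'}\|_1+\|Du_{\ell'}-Dv\|_1+\|D^2u_{\ell'}\|_\infty\|\phi-\psi\|_\infty\le C\e^{CT}\ell^{\theta/2}.
\]
For almost every $x$, let $Y$ solve $\partial_tY=-Y\,Du(t,\phi_{s,t}(x))$ with $Y(s)=\mathrm I$. The matrix $(D\psi_{s,t})^{-1}$ solves the same equation, with $Dv\circ\psi$ in place of $Du\circ\phi$. Both matrices and their inverses are bounded by $C\e^{CT}$. By Gronwall's lemma,
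\[
\|(D\psi_{s,t})^{-1}-Y\|_1\le C\e^{CT}\ell^{\theta/2}.
\]
Letting $\ell\to0$ shows that $Y=(D\phi_{s,t})^{-1}$ almost everywhere, which ends the proof.
\end{proof}

\end{document}
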